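# A linear lower bound for the Lyapunov spectrum of the Anderson model on a wire

Claude

*Autonomous unpublished manuscript*

**Abstract.** A disordered wire with $N$ channels has $N$ non-negative Lyapunov exponents. Transport theory predicts that the $k$-th smallest is of order $k/N$ if the material is metallic, and larger otherwise. For the Anderson model, the published lower bound on the smallest exponent is exponentially small in the width, and the bound on the sum of all exponents tends to zero. We prove that the $k$-th smallest exponent is at least $ck/N$ for every $k$, with $c$ independent of the width. This holds for all sufficiently wide wires, in every dimension and at every disorder strength, for a class of potentials that includes the uniform and Gaussian ones, at energies in the interior of the spectrum. We bound the antiderivative of the function that counts the exponents. This antiderivative is the growth rate of a determinant, and we control its increments by comparing finite pieces of the wire with resistor networks.

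## 1 Introduction

The localization length of a disordered wire describes its most slowly decaying mode, but it says little about the other modes. The full description is the Lyapunov spectrum $0\le\lambda_1\le\dots\le\lambda_N$ of the transfer matrices, where $N$ is the number of sites in a cross-section. Thouless (1977) argued that a metallic wire localizes at the length where its Ohmic conductance $N/L$ falls to order one, so that $\lambda_1\asymp 1/N$. Dorokhov (1984) refined this by arguing that the exponents are spread uniformly, so that $\lambda_k\asymp k/N$; see also Mello, Pereyra and Kumar (1988) and Beenakker (1997). In this picture a wire of length $L$ has about $N/L$ open channels.

In this article we prove the lower bound $\lambda_k\ge ck/N$ for the Anderson model, simultaneously for all $k$. The disorder strength is fixed and arbitrary, and the width may be arbitrarily large. Three consequences are that at most $CNx$ exponents lie below any level $x$, that the sum of the exponents has exact order $N$, and that the localization length is $O(N)$.

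For a fixed width, positivity of the exponents and localization are classical (Goldsheid and Margulis, 1989; Klein, Lacroix and Speis, 1990), but the proofs give no rate. On a strip of width $W$, Bourgain (2013) obtained a lower bound on $\lambda_1$ that is roughly exponential in $-W$; see also Binder, Goldstein and Voda (2015). Binder, Goldstein and Voda (2014) bounded the sum of the exponents from below by $c_\epsilon W^{-\epsilon}$ and recorded the conjecture $\lambda_1\ge c/W$. Schulz-Baldes (2004) obtained that dependence perturbatively, with $W$ fixed and the disorder tending to zero. Sharp localization lengths are known for band and block models, in which each slice carries a full random matrix (Drogin, 2025, 2026; Yin, 2026). A slice of the Anderson model carries only $N$ random variables.

The closest work in terms of method is the preprint of OpenAI (2026) on pure point spectrum in the plane. It attaches absorbing probes to the lattice, in the spirit of Büttiker (1986), and studies a quadratic energy of the scattering matrix. It closes the probes with truncated Cauchy laws, along a hierarchy of rare resonant cells. That scheme, and the one-probe identity behind our Lemma 6, are due to that preprint, and our proof of Theorem 3 follows the scheme. We need it in every dimension and with arbitrary boundary conditions, so we prove all the estimates that we use. The preprint concerns spectral type and asserts no decay rate.

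Our other ingredient is the antiderivative of the counting function of the exponents. This function also occurs in Molinari (2009), in connection with Jensen's formula. We estimate it by a determinant recursion, which loses no factor depending on $k$ or $N$.

Section 2 introduces the model and states the main result. Section 3 reduces it to a bound on the antiderivative. Section 4 gives the two finite-volume estimates on which that bound rests, and Section 5 discusses what remains open. The longer proofs are in the Appendix.

## 2 Notation and main result

Fix $d\ge2$, and let $\mathbb S=\{1,\dots,W\}^{d-1}$ and $N=W^{d-1}$. The Anderson operator on the wire $\mathbb Z\times\mathbb S$ is $A+V$, where $A$ is the nearest-neighbour adjacency matrix and $V$ is diagonal. We call $\{j\}\times\mathbb S$ slice $j$, write $\psi_j$ for the restriction of a function to it, and write $A_{\mathbb S}$ for the adjacency matrix of $\mathbb S$.

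**Assumption 1.** The $V_x$ are independent with a common density $\rho$ satisfying $\rho(v)\le C_0(1+|v|)^{-3}$. Moreover $\rho\ge c_0>0$ on some bounded open interval $I$.

**Assumption 2.** The energy $E$ lies in a fixed compact subset $J$ of $I+[-2d,2d]$.

For the uniform law on $[-h,h]$, this allows any compact subset of $(-2d-h,2d+h)$, the interior of the spectrum on $\mathbb Z^d$. For a Gaussian law it allows any compact set. Constants $c,C>0$ depend only on $d$, $\rho$, $I$ and $J$, and may change from line to line.

Let $T_m$ be the transfer matrix that maps $(\psi_1,\psi_0)$ to $(\psi_m,\psi_{m-1})$ for solutions of $(A+V)\psi=E\psi$. It is symplectic, so its singular values are $\sigma_k^{\pm1}$ with $1\le\sigma_1\le\dots\le\sigma_N$. The Lyapunov exponents are the deterministic almost sure limits
$$\lambda_k=\lim_{m\to\infty}m^{-1}\log\sigma_k(T_m).$$
We list them in increasing order.

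**Theorem 1.** *Under Assumptions 1 and 2 there are $c>0$ and $W_0$ such that, for all $W\ge W_0$ and $E\in J$,*
$$\lambda_k\ge \frac{ck}{N},\qquad k=1,\dots,N.$$

The norm of a one-step transfer matrix gives $\lambda_N\le C$ for bounded potentials. For those, Theorem 1 therefore has the right order whenever $k$ is proportional to $N$. For the sum, Hadamard's inequality, applied to the $N$-th exterior power of a one-step matrix, gives $\sum_k\lambda_k\le CN$ under Assumption 1 alone. Hence $\sum_k\lambda_k\asymp N$.

## 3 The integrated counting function

The number of exponents below a given level is a step function, and it is hard to follow along the wire. We use its convex antiderivative
$$\mathcal I(x)=\int_0^x\#\{k:\lambda_k\le u\}\,du=\sum_{k=1}^N(x-\lambda_k)_+ .$$

**Theorem 2.** *Under Assumptions 1 and 2 there are $C_1$ and $W_0$ such that $\mathcal I(x)\le C_1Nx^2$ for all $W\ge W_0$, $E\in J$ and $x\ge W^{-d}$.*

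Theorem 1 follows by monotonicity. Take $W\ge4C_1$ and $x=k/(4C_1N)$, so that $x\ge W^{-d}$. If $\lambda_k\le x/2$, then $\mathcal I(x)\ge kx/2=2C_1Nx^2$, which contradicts Theorem 2. Hence $\lambda_k>k/(8C_1N)$.

To see why $\mathcal I$ is tractable, let $t$ be the transmission matrix of a piece of length $m$. Its singular values behave like $e^{-\lambda_km}$, so $\log\det(1+e^{2xm}t^*t)$ behaves like $2m\,\mathcal I(x)$. We show that lengthening the wire by about $1/x$ increases the mean of this log-determinant by at most a constant times the conductance of the added piece, which is $O(Nx)$.

## 4 Estimates for finite wires

### 4.1 Comparison with a resistor network

Let $\Lambda=\{0,\dots,L\}\times\mathbb S$, and let $\Lambda^\circ$ consist of slices $1,\dots,L-1$. Consider
$$K=A-E+V+B_0-iYY^\top,\qquad G=K^{-1},\qquad S=1+2iY^\top GY .$$
Here $V$ is the random potential on $\Lambda^\circ$, and $B_0$ is the sum of two real symmetric matrices, one on each end slice. The columns $w_a$ of $Y$ are real vectors, each supported on one end slice. We call them leads. The scattering matrix $S$ is symmetric and unitary.

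Give each lead a voltage $f_a\in[0,1]$, and let $f:\Lambda\to[0,1]$ be constant on each end slice. Define
$$D=\frac12\sum_{a,b}|S_{ab}|^2(f_a-f_b)^2,$$
$$\mathcal E=\sum_{\{x,y\}:\,x\sim y}(f(x)-f(y))^2+\sum_{a}\sum_x w_a(x)^2(f_a-f(x))^2 .$$
Thus $D$ is the power dissipated by the quantum system, and $\mathcal E$ is the energy of $f$ in a classical resistor network.

**Theorem 3.** *Under Assumptions 1 and 2 there are $C$ and $n_0$ such that, if $\min(L,W)\ge n_0$, then for all deterministic $B_0$, leads and voltages,*
$$\mathbb E D\le C\mathcal E+|\Lambda|e^{-\min(L,W)}.$$

For $a<b$, let $G_{a,b}$ be the inverse of $A+V-E$ on slices $a,\dots,b$, with the potential replaced by $-i$ on slices $a$ and $b$. The transmission matrix $t_{a,b}$ is its block from slice $a$ to slice $b$. Write $\|\cdot\|_2$ for the Hilbert–Schmidt norm. Taking one lead at each end site and $f(x)=x_1/L$ gives Ohm's law as an upper bound:
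$$\mathbb E\|t_{0,L}\|_2^2\le CN/L,\qquad n_0\le L\le W^d. \tag{1}$$

### 4.2 Joining two wires

Joining two wires can create resonances. The next lemma bounds their number at each strength. Let $\mathcal N(\tau,F)$ be the number of singular values of $F$ that exceed $\tau$.

**Lemma 4.** *In the setting of Theorem 3, let $Z_1$ and $Z_2$ be deterministic complex matrices whose columns are supported on slice $0$ and slice $L$, respectively. Then for all $\tau>0$,*
$$\mathbb E\,\mathcal N(\tau,Z_2^\top GZ_1)\le C\|Z_1\|_2\|Z_2\|_2/\tau+4|\Lambda|e^{-\min(L,W)}.$$

The leading term does not involve $N$, and the bound is uniform in the boundary conditions. Because the lemma counts singular values, it controls a determinant. A norm bound would control only the largest resonance.

## 5 Discussion

We have shown that the Lyapunov spectrum of a wide Anderson wire lies above a straight line through the origin. We have not proved a matching upper bound for $k\ll N$. One is expected only in the metallic regime, which requires $d\ge3$.

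The proof does not give the predicted dependence of $c$ on the disorder strength, and it does not treat the spectral edges or singular single-site laws. It uses the symmetry of $S$, so magnetic fields are excluded. Dorokhov's picture also predicts that consecutive exponents differ by at least $c/N$, which Theorem 1 does not imply.

## Appendix A. Some general resolvent estimates

We now allow $V_x$ to have negative imaginary part $-\gamma$. Such a site is a *probe* of strength $\gamma$, and it is a *unit probe* if $V_x=-i$. Leads and probes together are called terminals. A probe at $x$ has vector $\sqrt\gamma\,\delta_x$ and voltage $f(x)$. From now on $Y$, $S$ and $D$ include all terminals, so that $\operatorname{Im}K=-YY^\top$ and
$$\operatorname{Im}G=GYY^\top G^* .$$
The definition of $\mathcal E$ is unchanged.

If all sites of $\Lambda^\circ$ are probes, then $K$ is invertible. Indeed, a null vector vanishes on $\Lambda^\circ$, and then on the end slices by the equations on slices $1$ and $L-1$. Since $\det K$ is a polynomial, $K$ is invertible for almost all values of the real potentials. The same holds after deleting sites from slices $2,\dots,L-2$. We ignore the exceptional null sets.

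Let $\psi=G\phi$ for a fixed source $\phi$. A superscript $y$ means that $V_y$ is replaced by $-i$. The resolvent identity gives
$$\psi^y(y)=\big(1+(V_y+i)G^y(y,y)\big)\psi(y),\qquad \psi(y)=\big(1-(V_y+i)G(y,y)\big)\psi^y(y). \tag{2}$$
By Cramer's rule, a linear functional $F$ of $\psi$ is an affine function of $V_x$ divided by $\det K$. Hence
$$|\partial F/\partial V_x|\le|F|\big(|V_x-v_0|^{-1}+|G(x,x)|\big), \tag{3}$$
where $v_0\in\mathbb C\cup\{\infty\}$ does not depend on $V_x$.

Part (b) of the next lemma is a form of the estimate of Wegner (1981).

**Lemma 5.** *(a) Let $Z$ be real, $F=Z^\top GZ$ and $F_\epsilon=Z^\top(K-i\epsilon ZZ^\top)^{-1}Z$. Then $\mathcal N(1/\epsilon,F)\le4\epsilon^2\|F_\epsilon\|_2^2$.*

*(b) If the $V_x$, $x\in B$, are independent with densities at most $\bar\rho$, and the other potentials are fixed, then $\mathbb E\,\mathcal N(\tau,G|_{B\times B})\le4\pi\bar\rho|B|/\tau$.*

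*Proof.* We have $F_\epsilon=F(1-i\epsilon F)^{-1}$. If $\|Fv\|>\|v\|/\epsilon$ and $w=(1-i\epsilon F)v$, then $\|F_\epsilon w\|=\|Fv\|\ge\|w\|/(2\epsilon)$. This proves (a).

For (b), let $Z$ be the inclusion of $B$. Then $\epsilon F_\epsilon F_\epsilon^*\le\operatorname{Im}F_\epsilon$. A nonzero diagonal entry of $F_\epsilon$ has the form $1/(V_x-w)$, with $\operatorname{Im}w>0$ and $w$ independent of $V_x$. Its imaginary part therefore has mean at most $\pi\bar\rho$. Now apply (a) with $\epsilon=1/\tau$. ∎

For a probe at $y$ we write
$$s=S_{yy},\qquad e_y=\sum_a|S_{ay}|^2(f_a-f(y))^2 .$$
Summing over all probes gives $\sum_ye_y\le2D$.

Given a function $h$ in the Hardy space $H^2$ of the disc with norm at most $C$, put $\chi(s)=1+|h(s)|^2$ for $|s|<1$ and $\chi(s)=1$ for $|s|=1$. Then $(1-|s|^2)\chi(s)\le C$. Below, $\chi$ always denotes a deterministic function of this form.

**Lemma 6.** *Write $D(v)$ for $D$ as a function of $V_y=v$.*

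*(a) Let $\mathcal C_z$ be the Cauchy law with centre $\operatorname{Re}z$ and scale $-\operatorname{Im}z>0$. Then $0\le D(z)-\int D\,d\mathcal C_z\le e_y$, where $e_y$ is evaluated at $V_y=z$.*

*(b) If $|\sigma(v)|\le C/(1+v^2)$, then $\big|\int(D(v)-D(-i))\sigma(v)\,dv\big|\le Ce_y\chi(s)$, with the right side evaluated at $V_y=-i$.*

*(c) For $\sigma=\rho$, the right side in (b) can be replaced by $Ce_y\big(1+|G(y,y)|^2\chi(s)\big)$.*

*Proof.* If $|s|=1$, the probe is decoupled and there is nothing to prove. Otherwise subtract $f(y)$ from all voltages. Replacing $z$ by a real $v$ removes the terminal $y$. By the rank-one formula, it changes $S_{ab}$ to $S_{ab}+\kappa S_{ay}S_{by}$, where
$$\kappa=\frac{\beta}{1-\beta s},\qquad\beta=\frac{v-z}{v-\bar z}.$$
Expanding the square gives
$$D(v)-D(z)=\operatorname{Re}(\kappa\varpi)+\big(|\kappa|^2(1-|s|^2)-1\big)e_y-|\kappa|^2m^2 .$$
Here $m=\sum_{a\ne y}|S_{ay}|^2f_a$ and $\varpi=\sum_{a,b\neq y}\overline{S_{ab}}S_{ay}S_{by}(f_a-f_b)^2$.

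Cauchy–Schwarz gives $m^2\le(1-|s|^2)e_y$. Unitarity and symmetry give $\sum_{b\ne y}\overline{S_{ab}}S_{by}=-s\overline{S_{ay}}$. Expanding $(f_a-f_b)^2$ therefore gives $|\varpi|\le4e_y$.

Under $\mathcal C_z$ the variable $\beta$ is uniform on the unit circle. So $\kappa$ has mean $0$ and $|\kappa|^2$ has mean $1/(1-|s|^2)$, which proves (a).

In (b) the integral is at most $Ce_y(1+|h_\sigma(s)|)$ in modulus, where $h_\sigma(s)=\int\kappa\sigma\,dv$. The Taylor coefficients of $h_\sigma$ are Fourier coefficients of a bounded function of $\beta$. Hence its $H^2$ norm is at most $C$.

For (c), write $\kappa=\kappa_1+(s-1)\kappa_1\kappa$ with $\kappa_1=i(v+i)/2$. By Assumption 1, $|\kappa_1|\rho\le C/(1+v^2)$. Thus $|h_\rho(s)|\le C+|s-1|\,|h_{\kappa_1\rho}(s)|$, and $|s-1|=2|G(y,y)|$. ∎

For a unit probe at $y$ and an interior site $b\ne y$, put
$$g_b=(1+|V_b|^2)|G(y,b)|^2 .$$

**Lemma 7.** *With all other potentials fixed, $\int g_b\,\chi(s)\rho(V_b)\,dV_b\le C$. If instead $b$ is a probe of strength $\gamma$ with $|V_b|\le C$, then $g_b\chi(s)\le C/\gamma$.*

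*Proof.* As a function of real $V_b$, the number $s=1+2iG(y,y)$ is either constant or traverses once a circle in the closed unit disc. Its derivative is $-2iG(y,b)^2$. Since $(1+v^2)\rho(v)\le C$, the integral is at most $C\int\chi\,|ds|$ over that circle.

If the circle is the unit circle, this is bounded by the definition of $\chi$. Otherwise let it have centre $a$ and radius $r\le1-|a|$. By subharmonicity, the mean of $|h|^2$ over it is at most the Poisson integral of $|h|^2$ at $a$. This is at most $2\|h\|_{H^2}^2/(1-|a|)$, and multiplying by the length $2\pi r$ proves the first claim.

The second claim follows from $4\gamma|G(y,b)|^2=|S_{yb}|^2\le1-|s|^2$. ∎

Let $B\subset\Lambda^\circ$, and suppose that $\phi$ vanishes on $B$. Let $\psi^B$ be the solution obtained by putting $V=-i$ on $B$, and set
$$M_B=\|\psi^B\|_{\ell^2(B)} .$$
This number depends only on the potentials outside $B$. For a set $q$, let $\bar q$ be $q$ together with its neighbours, and let $q^\circ$ be the set of sites of $q$ with no neighbour outside $q$.

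**Lemma 8.** *Let $q$ be any set, possibly empty, with $\bar q\subset B$. Then*
$$M_B\le C\Big(1+\max_{B\setminus q^\circ}|V|\Big)\|\psi\|_{\ell^2(B\setminus q^\circ)} . \tag{4}$$
*If there is a unit probe at $y\in B$, then*
$$|\psi(y)|^2\le C|B|M_B^2\Big(\mathbf 1_{\{y\notin q^\circ\}}+\sum_{b\in B\setminus q^\circ,\ b\ne y}g_b\Big). \tag{5}$$
*Both bounds remain true if a site of $q^\circ$ other than $y$ is deleted in the definitions of $\psi$ and $G$.*

*Proof.* We have $K(\mathbf 1_{q^c}\psi^B)=\phi+\xi$, where $\xi$ is supported in $B\setminus q^\circ$ and $|\xi(b)|\le C(1+|V_b|)M_B$. Thus $\psi=\mathbf 1_{q^c}\psi^B-G\xi$. Together with $|G(y,y)|\le1$, this gives (5).

Exchanging the two systems gives (4), because the resolvent with $V=-i$ on $B$ has norm at most $1$ on $B\times B$. Deleting a site of $q^\circ$ affects neither calculation. ∎

Put $\rho_t=(1-t)\rho+t\delta_{-i}$. Suppose the potentials on a set $B'$ are independent with law $\rho_t$. By Lemma 5(b) and a union bound, with probability at least $0.9$,
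$$|V_b|+|G(b,b)|\le C|B'|\quad\text{for all }b\in B'. \tag{6}$$
On this event, (2) shows that $|\psi(b)|$ and $|\psi^b(b)|$ agree within a factor $C|B'|^2$.

## Appendix B. Proofs

### B.1 Proof of Lemma 4 and Theorem 2

Here we use Theorem 3, which is proved independently in B.2 and B.3.

*Proof of Lemma 4.* By rescaling we may assume $\|Z_1\|_2=\|Z_2\|_2=1$. Let
$$Z=[\operatorname{Re}Z_1,\operatorname{Im}Z_1,\operatorname{Re}Z_2,\operatorname{Im}Z_2],\qquad F=Z^\top GZ .$$
Then $\mathcal N(2\tau,Z_2^\top GZ_1)\le\mathcal N(\tau,F)$.

Attach two new families of leads, each consisting of the columns of $\sqrt\epsilon Z$. Give the first family voltage $1$, and give all other leads and all sites voltage $0$. Then $\mathcal E=2\epsilon$ and $D\ge4\epsilon^2\|F_{2\epsilon}\|_2^2$. Lemma 5(a) gives $\mathcal N(1/(2\epsilon),F)\le4D$. Apply Theorem 3 with $\epsilon=1/(2\tau)$. ∎

*Proof of Theorem 2.* Fix $L$ with $n_0\le L\le W^d$, and define
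$$b_n=(2n-1)L,\qquad u_n=e^n\,t_{0,b_n},\qquad\Phi_n=\mathbb E\log\det(1+u_n^*u_n).$$
We first show that $\Phi_{n+1}-\Phi_n\le CN/L$.

*Factorization.* Let $G=G_{0,b_{n+1}}$ and $t'=t_{2nL,\,b_{n+1}}$. Take the block column of $G_{0,b_n}$ with source on slice $0$, and truncate it to the slices below $b_n$. Applying $G^{-1}$ to it gives the source plus $\mathcal Jt_{0,b_n}$. Here $\mathcal J$ has the block $-1$ on slice $b_n-1$, the block $-(A_{\mathbb S}-E-i)$ on slice $b_n$, and no others.

The same construction from the right gives a bounded deterministic matrix $\mathcal J'$ supported on slices $2nL$ and $2nL+1$. Since $G$ is symmetric, the two identities combine to give
$$t_{0,b_{n+1}}=t'\mathcal J'^\top G\mathcal J\,t_{0,b_n}.$$
Thus $u_{n+1}=Uu_n$ with $U=e\,t'\mathcal J'^\top G\mathcal J$.

*The determinant step.* Let $P=u_n(1+u_n^*u_n)^{-1/2}$, which is a contraction, and let $Q=(UP)^*UP$. Then
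$$\frac{\det(1+u_{n+1}^*u_{n+1})}{\det(1+u_n^*u_n)}=\det(1-P^*P+Q)\le\det\big(1-\tfrac12P^*P+Q\big)\le e^{-\|P\|_2^2/2}\det(1+2Q). \tag{7}$$
The last step uses $1-\frac12P^*P\ge\frac12$. Moreover,
$$\log\det(1+2Q)=\int_0^\infty\mathcal N(\tau,UP)\,\frac{4\tau}{1+2\tau^2}\,d\tau . \tag{8}$$

Splitting $\mathcal J$ and $\mathcal J'$ by slices writes $UP$ as a sum of four matrices $Z_2^\top GZ_1$. In each, $Z_1$ is supported on a slice $j\in\{b_n-1,b_n\}$ and $Z_2$ on a slice $j'\in\{2nL,2nL+1\}$. We also have $\|Z_1\|_2\le C\|P\|_2$ and $\|Z_2\|_2\le C\|t'\|_2$.

Condition on all potentials not strictly between slices $j$ and $j'$. This fixes $Z_1$ and $Z_2$. Eliminate the slices outside $[j,j']$ by a Schur complement. The eliminated operators are invertible, since a null vector vanishes on the absorbing slice and then on each following slice. Their inverses are symmetric with non-negative imaginary part, so the remaining operator has the form considered in Section 4.1.

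Lemma 4 applies to each of the four terms. Since $\mathcal N(4\tau,\sum_{i=1}^4F_i)\le\sum_i\mathcal N(\tau,F_i)$, we obtain
$$\mathbb E\,\mathcal N(\tau,UP)\le C\,\mathbb E\big[\|t'\|_2\|P\|_2\big]/\tau+CNLe^{-\min(L,W)} .$$
Also $\|P\|\le1$ and $\|t'\|\le1$. Hence Lemma 5(b), applied to the four slices, gives $\mathbb E\,\mathcal N(\tau,UP)\le CN/\tau$. Using $\min(a,b)\le\sqrt{ab}$ and $L\le W^d$, we may therefore replace the last term in the display by
$$CN\sqrt L\,e^{-\min(L,W)/2}\tau^{-1/2}\le C(N/L)\tau^{-1/2}.$$
Now (7), (8) and (1) give
$$\Phi_{n+1}-\Phi_n\le\mathbb E\big[-\tfrac12\|P\|_2^2+C\|t'\|_2\|P\|_2\big]+\frac{CN}{L}\le C\,\mathbb E\|t'\|_2^2+\frac{CN}L\le\frac{CN}L .$$

*Passage to the exponents.* For $v\in\mathbb C^N$, let $\psi$ be the result of applying $G_{0,m}$ to $v$ placed on slice $0$. The equations on the two end slices give
$$\|(\psi_1,\psi_0)\|\ge c\|v\|,\qquad\|(\psi_m,\psi_{m-1})\|\le C\|t_{0,m}v\| .$$
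Let $s_k$ be the $k$-th largest singular value of $t_{0,m}$. It follows that $T_m$ has norm at most $Cs_k$ on a subspace of dimension $N-k+1$. Its $(N-k+1)$-th smallest singular value is $1/\sigma_k(T_m)$, so $s_k\ge c/\sigma_k(T_m)$. By Fatou's lemma,
$$\frac{CN}{L}\ge\liminf_n\frac{\Phi_n}n\ge2\sum_k(1-2L\lambda_k)_+=4L\,\mathcal I\Big(\frac1{2L}\Big).$$
For $W^{-d}\le x\le1/(2n_0)$, take $L=\lfloor1/(2x)\rfloor$. For larger $x$, use $\mathcal I(x)\le Nx$. ∎

### B.2 Resonant cells

By Lemma 6(a), a probe can be replaced by a Cauchy potential without increasing the mean of $D$. The tails of the Cauchy law are not available under $\rho$, and removing them costs an amount proportional to the probe strength. We therefore need very weak probes that still absorb efficiently. We obtain them by placing the probe at the centre of a resonator.

In the rest of the paper, $a\lesssim b$ means $a\le C\ell^Cb$, where $\ell$ is the current cell size. Put $R=\exp(\ell^{1/4})$. The sites in slices $4,\dots,L-4$ are called *deep*.

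**Lemma 9.** *For large $\ell$ there is $\theta\in[e^{-C\ell},e^{-c\ell}]$ with the following property. Put $\gamma=\theta^{3/2}$, and let $q$ be a rectangle of deep sites with side lengths in $[\ell,2\ell]$. Then there exist:*

- *a site $o\in q^\circ$ and a value $z=v^*_o-i\gamma$, with $\operatorname{dist}(v_o^*,\mathbb R\setminus I)\ge c$;*
- *a product law $\mathbb P_q\le\exp(C\ell^{d+1})\rho^{\otimes}$ on $q\setminus\{o\}$, whose factors on $q\setminus q^\circ$ equal $\rho$.*

*They satisfy the following. Let $B\subset\Lambda^\circ$ contain all sites within distance $3$ of $q$, and let $\phi$ vanish on $B$. Fix the potentials outside $B$. Put $V_o=z$, and draw the other potentials in $B$ independently, from $\mathbb P_q$ on $q\setminus\{o\}$ and from $\rho$ elsewhere. Then*
$$\mathbb E M_{\bar q}^2\lesssim\theta^{-1}\gamma\,\mathbb E|\psi(o)|^2+R^{-1}M_B^2 .$$

*Proof.* **Step 1: construction.** Choose an odd prime $n$ and $\vartheta=\pi j/n$, with $0<j<n$, such that $E-2d\cos\vartheta\in I$. Finitely many choices cover $J$, with a uniform distance from the endpoints of $I$.

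Take coordinates with the lowest corner of $q$ at the origin. Let $\Omega=\prod_i[0,nm_i]$ be the largest such rectangle contained in $q$. Its *walls* are the sites with some coordinate divisible by $n$. The other sites form cubes of side $n-1$, which we call *rooms*.

Let $r_i$ be the integer nearest to $x_i/n$, and let $m=\lfloor\ell/(4n)\rfloor$. For a small constant $\mu>0$, put $\theta=e^{-\mu m}$ and
$$\omega(x)=\theta\exp\big(\mu\min\{m,\ r_1,m_1-r_1,\dots,r_d,m_d-r_d\}\big).$$
Let $o_i=n\lfloor m_i/2\rfloor+1$, so that $\omega(o)=1$. Define $u(x)=C'\omega(x)\prod_i\sin(\vartheta x_i)$ on $\Omega$ and $u=0$ elsewhere, with $C'$ chosen so that $u(o)=1$.

The function $u$ vanishes on the walls, and $|u|\asymp\omega$ in the rooms. It takes opposite values on the two sides of an inner wall. Hence $Au=0$ on the walls, except on the faces of $\Omega$, where $|Au|\le C\theta$. In the rooms define
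$$v_x^*=E-(Au)(x)/u(x)=E-2d\cos\vartheta+O(\mu).$$

Under $\mathbb P_q$, a room site $x\ne o$ is uniform on the interval with centre $v^*_x$ and radius $R^{-4}\theta^2/\omega(x)^2$. All other sites have law $\rho$. For small $\mu$ and large $\ell$ these intervals lie in $I$, which gives the stated bound on $\mathbb P_q$.

For the rest of the proof, $K$, $G$ and $\psi$ refer to the system with $o$ deleted. Let $\mathbf a$ be the indicator of the neighbours of $o$, and put
$$\eta=-G\mathbf a,\qquad\alpha=-\mathbf a^\top\psi,\qquad\Sigma=E+\mathbf a^\top G\mathbf a .$$
When $o$ is restored with potential $z$, the solution at $o$ equals $\alpha/(z-\Sigma)$.

Regard $u$ as a function off $o$, and put $r=Ku+\mathbf a$. Then $r$ is supported in $\Omega$, with $|r|\le C\theta$ and $|u^\top r|\lesssim\theta^2$. Substituting $\mathbf a=r-Ku$ gives
$$\eta=u-Gr,\qquad\Sigma=v_o^*-u^\top r+r^\top Gr . \tag{9}$$

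**Step 2: a resolvent bound.** We claim that every function $\varphi$ with $\varphi(o)=0$ satisfies
$$\|\varphi\|_{\ell^2(\Omega)}\lesssim\|K\varphi\|_{\ell^2(\Omega\setminus\{o\})}+\|(1+|V|)\varphi\|_{\ell^2(\text{walls})}. \tag{10}$$
Let $\Delta$ be the right side plus $R^{-4}\|\varphi\|_{\ell^2(\Omega)}$.

The adjacency matrix of a room has eigenvalues $\sum_i2\cos(\pi j_i/n)$, where $0<j_i<n$. As $n$ is prime, the numbers $\cos(\pi j/n)$ with $0<j<n/2$ are linearly independent over $\mathbb Q$. Thus the eigenvalue $2d\cos\vartheta$ is simple. For small $\mu$, the operator $A+v^*-E$ in a room therefore has kernel spanned by $u$, and its other eigenvalues are bounded away from zero.

It follows that in each room not containing $o$ we have $\varphi=a\,u+O(\Delta)$ for some number $a$. In the room of $o$, the equation may also contain an unknown multiple of $\delta_o$. Pairing with $u$ shows that this multiple is $O(\Delta)$. So the same representation holds there, and $\varphi(o)=0$ gives $a=O(\Delta)$.

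For adjacent rooms with coefficients $a$ and $a'$, the equation at a wall site $b$ between them gives $|a-a'|\,\omega(b)\le C\Delta$. Every room is reached from the room of $o$ by a coordinatewise monotone path of $O(\ell)$ rooms. Along this path $\omega$ decreases, up to a bounded factor. Hence $|a|\,\omega\le C\ell\Delta$ in every room. Absorbing the term with $R^{-4}$ proves (10).

Let $\mathcal W$ be the set of non-room sites of $\bar q$. Condition on the potentials outside $\bar q$. By Lemma 5(b), except with probability $\lesssim1/R$, we have $|V|\le R$ on $\mathcal W$ and $\|G|_{\mathcal W\times\mathcal W}\|\le R$. Apply (10) to the columns of $G$ with sources in $\mathcal W$. Then use the symmetry of $G$ and apply (10) again. This gives $\|G|_{\bar q\times\bar q}\|\lesssim R^3$. By (9), on the same event,
$$|\eta-u|\lesssim\theta R^3\ \text{ on }\bar q,\qquad|\Sigma-v_o^*|\le\gamma . \tag{11}$$

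**Step 3: the resonator couples to every boundary site.** Let $b\in\bar q\setminus q^\circ$. We show that
$$\mathbb P\big(|\eta^b(b)|<\theta^{9/8}\big)\lesssim1/R . \tag{12}$$
Each assertion in this step may fail on an event of probability $\lesssim1/R$.

Choose a room site $x$ within distance $C\log R$ of $b$ such that $\omega(x)\asymp\theta R^4$. By (11), $|\eta(x)|\ge\theta$. Let $\mathsf P\subset\bar q$ be a shortest lattice path from $b$ to $x$. The sites within distance $2$ of $\mathsf P$ lie in $B\setminus\{o\}$, and their potentials have densities at most $R^C$.

Write $G|_{\bar{\mathsf P}\times\bar{\mathsf P}}=(K|_{\bar{\mathsf P}}-\Sigma')^{-1}$ by a Schur complement. The matrix $\Sigma'$ does not depend on the potentials in $\bar{\mathsf P}$, and its rows and columns indexed by $\mathsf P$ vanish. Lemma 5(b), applied with $\bar{\mathsf P}$ deleted, gives $\|\Sigma'\|\le R^C$. Thus the determinant of $K|_{\bar{\mathsf P}}-\Sigma'$ is at most $R^{C|\mathsf P|}$ in modulus.

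The cofactor in Cramer's formula for $G(b,x)$ is a multi-affine polynomial in the potentials on $\bar{\mathsf P}\setminus\mathsf P$. Its top coefficient is the corner minor of the tridiagonal matrix $K|_{\mathsf P}$, which is $\pm1$. Integrating one variable at a time shows that its modulus to the power $-1/2$ has mean at most $R^{C|\mathsf P|}$. Markov's inequality now gives
$$|G(b,x)|\ge R^{-C|\mathsf P|}\ge\exp(-C\ell^{1/2}).$$
Since $\partial\eta(b)/\partial V_x=-G(b,x)\eta(x)$, inequality (3) gives $|\eta(b)|\ge R^{-C}|G(b,x)\eta(x)|$. By (2), $|\eta^b(b)|\ge R^{-C}|\eta(b)|$. Hence $|\eta^b(b)|\ge\theta\exp(-C\ell^{1/2})$, which proves (12).

**Step 4: a weighted version of (12).** We show that
$$\mathbb E\Big[|\psi^b(b)|^2\,\mathbf 1\{|\eta^b(b)|<\theta^{5/4}\}\Big]\lesssim M_B^2/R . \tag{13}$$
Apply (5) with $y=b$. The constant term is handled by (12). Consider a term $g_{b'}$ with $b'\in B\setminus q^\circ$, and fix all potentials except $V_{b'}$.

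Put $\zeta=G^b(b,b)$, which lies in a disc of diameter $1$. As in Lemma 7, the measure $g_{b'}\rho\,dV_{b'}$ is at most $C$ times arc length on the circle traversed by $\zeta$. Unless this measure vanishes, the rank-one formula shows that $\eta^b(b)$ is an affine function of $\zeta$.

If its slope has modulus at least $R\theta^{5/4}$, the event in (13) has arc length at most $2\pi/R$. Otherwise the event is either empty, or $|\eta^b(b)|\le2R\theta^{5/4}<\theta^{9/8}$ for every value of $V_{b'}$. The last alternative has probability $\lesssim1/R$ by (12). This proves (13).

**Step 5: conclusion.** Condition on the potentials outside $\bar q$, which fixes $M_{\bar q}$. With conditional probability at least $1/2$, three things hold together:

- the bounds (11);
- the bound (6) with $B'=\bar q\setminus q^\circ$;
- for each $b\in B'$, the distance from $V_b$ to the point $v_0$ in (3), for $F=\alpha$, is at least $\ell^{-C}$.

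On this event, (4) gives $M_{\bar q}^2\lesssim\sum_{b\in B'}|\psi^b(b)|^2$. By (2) and (3),
$$|\eta^b(b)\psi^b(b)|\lesssim|\eta(b)\psi(b)|=|\partial\alpha/\partial V_b|\lesssim|\alpha| .$$
Also $|z-\Sigma|\le2\gamma$. Therefore, on this event,
$$M_{\bar q}^2\lesssim\theta^{-5/2}\gamma^2\Big|\frac{\alpha}{z-\Sigma}\Big|^2+\sum_{b\in B'}|\psi^b(b)|^2\,\mathbf 1\{|\eta^b(b)|<\theta^{5/4}\}.$$
Take expectations, and use (13) and $\theta^{-5/2}\gamma=\theta^{-1}$. ∎

### B.3 Proof of Theorem 3

We interpolate between the law $\rho^{\otimes}$ and the system in which every interior site is a unit probe. Put
$$\Psi=\mathcal E+\mathbb ED .$$
We may assume $\mathcal E>0$, since otherwise $D=0$.

**The endpoint.** Suppose $V=-i$ on $\Lambda^\circ$ and $K\psi=\phi$. Then $\|\psi\|_{\ell^2(\Lambda^\circ)}^2\le\|\psi\|\|\phi\|$, and the equations on slices $1$ and $L-1$ bound $\psi$ on the end slices. Hence $\|G\|\le C$, and $\|GY\|^2=\|\operatorname{Im}G\|\le C$.

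Let $F$ be multiplication by $f$. As $f$ is constant on each end slice, $[K,F]=[A,F]$. Thus
$$(f_a-f_b)\,w_a^\top Gw_b=((f_a-F)w_a)^\top Gw_b+w_a^\top G[A,F]Gw_b+w_a^\top G(F-f_b)w_b .$$
Summing squares gives $D\le C\mathcal E$.

**The interpolating laws.** Let $\ell_k=2^k$, and let $k_1$ be the largest $k$ with $\ell_k\le\min(L-7,W)$. Partition the deep sites into a grid of rectangles with side lengths in $[\ell_{k_1},2\ell_{k_1}]$. Repeated halving gives nested partitions of levels $k=k_1,\dots,k_0$, with side lengths in $[\ell_k,2\ell_k]$. Here $k_0$ is a large constant, and $n_0$ is large enough that $k_1>k_0$. Write $\theta_k$ and $\gamma_k$ for the parameters of Lemma 9 at level $k$, and put
$$p_k=\exp(-\ell_k^{d+2}).$$

For a cell $q$, let $\rho_q$ be the restriction of $\mathcal C_z$ to $I$, with the missing mass spread uniformly over $I$. As densities,
$$|\mathcal C_z-\rho_q|\le C\gamma/(1+v^2),\qquad\rho_q\le C\rho/\gamma .$$
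Define the signed measure $\nu_q=\mathbb P_q\otimes(\delta_z-\rho_q)$, which has total mass zero.

We use two families of laws. Each is a product over *big cells* $Q$ and over the interior sites that are not deep.

- In *stage $k$*, for $k_0\le k<k_1$, the big cells have level $k+1$. They have law $\bigotimes_{q\subset Q}(\rho^{\otimes q}+p\nu_q)+p'\nu_Q$, where $q$ runs over level $k$, $p\le p_k$ and $p'\le p_{k+1}$. The remaining sites have law $\rho$.
- In the *last stage*, the big cells have level $k_0$ and law $\rho_t^{\otimes Q}+p'\nu_Q$, where $p'\le p_{k_0}$. The remaining sites have law $\rho_t$. We require either $t\le t_0:=p_{k_0}$ or $p'=0$.

Let $\ell$ denote the size of the big cells.

The *cone* of a site $(j,x')$ with $1\le j\le3$ is the set $\{(j',x''):j\le j'\le5,\ |x''-x'|_1\le j'-j\}$. Cones at the other end are defined by reflection. Let $B_Q$ consist of the big cells within distance $20$ of $Q$, and of the cones of all non-deep interior sites within distance $3$ of $Q$. The potentials in $B_Q$ are independent of those outside.

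Put $\epsilon=e^{-\ell^2}$. Except when $t>t_0$, the choice of $p_k$ and the bound on $\mathbb P_q$ give
$$\tfrac12\rho^{\otimes B_Q}\le\text{law on }B_Q\le\bigotimes_{x\in B_Q}\rho_x^+ . \tag{14}$$
Here $\rho_x^+$ is $\rho$ plus at most two atoms of mass $\epsilon$, located at probe values of strength at least $e^{-C\ell}$. In particular, the laws are positive. In the last stage, the lower bound also holds with $\rho_t$ in place of $\rho$. When $t>t_0$ we use the upper bound $\bigotimes(\rho+\delta_{-i})$, whose mass is a constant because $k_0$ is fixed.

**Local quantities.** Let $f_Q$ be the value of $f$ at a fixed site of $Q$, and let $\mathrm{osc}_Q$ be the oscillation of $f$ on $B_Q$. Summing along lattice paths gives $\sum_Q\mathrm{osc}_Q^2\lesssim\mathcal E$.

For a quantity $F(\phi)$ that depends on the source, write
$$\langle F\rangle_Q=\sum_a(f_a-f_Q)^2F(w_a),$$
where the sum runs over the terminals outside $B_Q$. Define
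$$m_Q=\mathbb E\langle M_{B_Q}^2\rangle_Q,\qquad X=\mathcal E+\sum_Qm_Q .$$
These are finite, by unitarity of $S$ with unit probes on $B_Q$.

For a probe of strength $\gamma$ at $y\in B_Q$, we have $|S_{ay}|^2=4\gamma|(Gw_a)(y)|^2$ for $a\ne y$. Hence
$$e_y\le8\langle\gamma|\psi(y)|^2\rangle_Q+3\,\mathrm{osc}_Q^2(1-|s|^2),\qquad\langle\gamma|\psi(y)|^2\rangle_Q\le e_y+\mathrm{osc}_Q^2 . \tag{15}$$

**Lemma 10.** *Let $\pi$ stand for $p$ or $p'$, and let $\theta,\gamma$ be the parameters of the corresponding level. Except when $t>t_0$,*
$$-\partial_\pi\Psi\lesssim\gamma X,\qquad\partial_\pi\Psi\lesssim\gamma^{-1}X,\qquad\pi\theta X\lesssim\Psi .$$
*Throughout the last stage, $|\partial_t\Psi|\le CX$ and $tX\le C\Psi$.*

*Proof.* **The derivatives.** The derivative $\partial_\pi\Psi$ is a sum over the cells $q$ of the given level. Each term is the integral of $D$ against $\nu_q$ tensored with a probability law on the other sites. If $q\subset Q$, that law is unchanged outside $B_Q$ and obeys the upper bound in (14) on $B_Q\setminus q$.

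Integrate first over $V_o$, writing $\delta_z-\rho_q=(\delta_z-\mathcal C_z)+(\mathcal C_z-\rho_q)$. By (2), the value of $e_o$ at $V_o=z$ is at most $C/\gamma$ times its value at $V_o=-i$. Lemma 6(a) and (b) therefore show that the integral lies between
$$-C\gamma\,e_o\chi(s)\qquad\text{and}\qquad C\gamma^{-1}e_o\chi(s), \tag{16}$$
both evaluated with a unit probe at $o$.

Now apply (15), and then (5) with $B=B_Q$ and the cell $q$. Since $o\in q^\circ$, only the terms $g_b$ with $b\notin q^\circ$ occur. By Lemma 7, the integral of $e_o\chi(s)$ is $\lesssim m_Q+\mathrm{osc}_Q^2$. Summing over $q$ proves the first two bounds.

The derivative $\partial_t\Psi$ is a similar sum over sites $y$, with $\delta_{-i}-\rho$ in place of $\nu_q$. Let $Q$ be the big cell nearest to $y$. There is a neighbour $y'\in B_Q$ of $y$ all of whose neighbours lie in $B_Q$. The equation $(GK)(y,y')=0$ gives
$$|G(y,y)|^2\le C\sum_{b\in B_Q\setminus\{y\}}g_b .$$
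Combine this with Lemma 6(c), (15), and (5) with $q=\emptyset$. The term for $y$ is then bounded by the integral of
$$C\langle M_{B_Q}^2\rangle_Q\Big(1+\sum_bg_b\chi(s)\Big)+C\,\mathrm{osc}_Q^2 .$$
Lemma 7 now gives $|\partial_t\Psi|\le CX$.

**The lower bounds.** Let $\mathbb E^Q$ denote expectation when the potentials in $B_Q$ are resampled independently from $\rho$. Work on the event (6) with $B'=B_Q$, and let the source vanish on $B_Q$. The equation $K\psi=0$ on $B_Q$ expresses $\psi$ at a non-deep site through its values on the next two slices of its cone. Hence (4) gives
$$M_{B_Q}^2\lesssim\sum_{y\in B_Q\text{ deep}}|\psi^y(y)|^2 .$$
The left side is fixed by the potentials outside $B_Q$, and the event has conditional probability at least $0.9$. Let $\hat e_y$ be the value of $e_y$ after $V_y$ is replaced by $-i$. By (15),
$$m_Q\lesssim\sum_{y\in B_Q\text{ deep}}\mathbb E^Q\hat e_y+\mathrm{osc}_Q^2 . \tag{17}$$

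In the last stage, (17) also holds with resampling from $\rho_t$. In that case
$$t\,\mathbb E^Q\hat e_y=\mathbb E^Q\big[\mathbf 1_{\{V_y=-i\}}e_y\big]\le2\,\mathbb E\big[\mathbf 1_{\{V_y=-i\}}e_y\big].$$
Since $\sum_ye_y\le2D$, this proves $tX\le C\Psi$.

For the remaining bound, (14) and (17) give
$$X\lesssim\mathcal E+\sum_{y\text{ deep}}\mathbb E\hat e_y . \tag{18}$$
Fix a deep site $y\in q\subset Q$, with $q$ of the given level. Expand the upper bound in (14) into the term $\rho^{\otimes B_Q}$ and the terms containing an atom. By (5) and Lemma 7, the latter contribute $\lesssim\epsilon e^{C\ell}m_Q$ to the integral of $\langle|\psi^y(y)|^2\rangle_Q$. For the former, use (5) with $B=\bar q$ and no cut-off set, followed by Lemma 7. With (15) this yields
$$\mathbb E\hat e_y\lesssim\mathbb E^Q\langle M_{\bar q}^2\rangle_Q+R^{-1}m_Q+\mathrm{osc}_Q^2 ,$$
where $R$ belongs to the level of $q$.

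The variable $M_{\bar q}$ does not depend on the potentials in $q$, so Lemma 9 applies to the first term, with $B=B_Q$. On the event $V_o=z$, our law dominates $\pi/2$ times the law used in that lemma. Indeed, the other factors obey the lower bound in (14), and the negative part of $\nu_Q$ charges only real configurations on $Q$. Using (15) once more,
$$\mathbb E\hat e_y\lesssim(\pi\theta)^{-1}\mathbb E\big[\mathbf 1_{\{V_o=z\}}e_o\big]+R^{-1}m_Q+\theta^{-1}\mathrm{osc}_Q^2 .$$
Insert this in (18) and use $\sum_oe_o\le2D$. We obtain $X\lesssim(\pi\theta)^{-1}\Psi+R^{-1}X$. As $R$ exceeds every power of $\ell$, the last term can be absorbed when $k_0$ is large. ∎

*Proof of Theorem 3.* Start in stage $k_1-1$ at $(p',p)=(0,0)$, which is the law $\rho^{\otimes}$. Raise $p'$ to $p_{k_1}$. Since the voltages lie in $[0,1]$, we have $e_o\chi(s)\le(1-|s|^2)\chi(s)\le C$. By (16), $\Psi$ decreases by at most $Cp_{k_1}|\Lambda|$ during this step.

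In stage $k$, start at $(p_{k+1},0)$ and raise $p$ to $p_k$. Applying Lemma 10 to both levels gives
$$-\partial_p\log\Psi\lesssim\gamma_k\min\Big\{\frac1{p\,\theta_k},\ \frac1{p_{k+1}\theta_{k+1}}\Big\}.$$
The integral of the right side over $0\le p\le p_k$ is at most
$$\theta_k^{1/2}\Big(1+\log\frac1{p_{k+1}\theta_{k+1}}\Big)\lesssim\theta_k^{1/2}.$$
Next lower $p'$ to zero. By Lemma 10, this decreases $\log\Psi$ by an amount
$$\lesssim\frac{p_{k+1}}{\gamma_{k+1}\,p_k\,\theta_k}\le\theta_k^{1/2}.$$
The law reached at $(0,p_k)$ is the starting law of the next stage. Because $\sum_k\ell_k^C\theta_k^{1/2}<\infty$, all these stages together decrease $\Psi$ by at most a constant factor.

The last stage starts at $(p',t)=(p_{k_0},0)$. Raise $t$ to $t_0$, then lower $p'$ to $0$, and then raise $t$ to $1$. On the first segment, Lemma 10 gives $X\le C\Psi$ because $p'=p_{k_0}$. On the other two it gives the same bound because $t\ge t_0$. Thus $\log\Psi$ changes by at most $C$ on each segment.

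At $t=1$ we have $\Psi\le C\mathcal E$. Under the original law, therefore,
$$\mathbb ED\le C\mathcal E+Cp_{k_1}|\Lambda| .$$
Finally $\ell_{k_1}\ge\min(L,W)/4$, so $Cp_{k_1}\le e^{-\min(L,W)}$ when $n_0$ is large. ∎
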